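\documentclass[12pt,onecolumn]{IEEEtran}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\defined}{\triangleq}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\QQ}{{\mathcal Q}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\bu}{{\mathbf u}}
\newcommand{\bc}{{\mathbf c}}

\begin{document}

\title{Superlinear Lower Bounds for Secret Sharing via Auxiliary Random Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Determining how large the shares of a secret sharing scheme must be is a long-standing problem. For arbitrary schemes on $n$ participants, the best published lower bound on the largest share is of order $n$ times the size of the secret. This is also the most that the linear programming bound based on Shannon inequalities can give, and it has been open whether any access structure has a superlinear information ratio. This paper answers the question in the affirmative. We give explicit access structures for which the joint entropy of the shares is $\Omega(n^{2+1/91})$ times the entropy of the secret. The average share is therefore $\Omega(n^{1+1/91})$ times as large as the secret. The bound holds for nonlinear schemes, for secrets of every size, and even when a small constant fraction of the secret may be lost or leaked. The proof adds auxiliary random variables to a given scheme. If the shares are small, these variables carry little information and yet can replace whole groups of participants in reconstruction, which leads to a contradiction.
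\end{abstract}

\section{Introduction}

A secret sharing scheme distributes a secret among $n$ participants so that prescribed coalitions can recover it while all other coalitions learn nothing \cite{Sha79,Bla79}. The family of authorised coalitions is called the access structure. Every access structure can be realised \cite{ItoSaiNis87}, and the basic question is how large the shares must be. The usual measure is the information ratio, which is the size of the largest share divided by the size of the secret. The best general constructions have shares of exponential size (see \cite{Nir26}).

Lower bounds are far smaller. They are normally obtained by writing correctness and privacy as constraints on entropies and applying Shannon inequalities \cite{CapDeSGarVac93}, which amounts to solving a linear program (LP). In this way Csirmaz proved a bound of $\Omega(n/\log n)$ for the largest share \cite{Csi97} and of $\Omega(n^{2}/\log n)$ for the total \cite{Csi96}. Williamson recently removed the logarithm from both \cite{Wil26}. This exhausts the method, because Csirmaz had also shown that the LP bound on the information ratio never exceeds $n$ \cite{Csi97}.

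Non-Shannon inequalities, which originate in \cite{ZhaYeu98}, have improved the bounds for particular access structures \cite{BeiLivPad08,FarKacMarPad18,GurRom19}. However, Beimel and Orlov showed that no inequality in four or five variables, and none of the other inequalities then known, can give a superlinear bound \cite{BeiOrl09} (see also \cite{MarPadYan16}).

Stronger bounds have required an extra hypothesis. Superpolynomial and exponential bounds are known for linear schemes \cite{BabGalWig99,PitRob18}. Larsen and Simkin proved that for some access structure either the shares are exponentially long or reconstruction is exponentially complex \cite{LarSim20}. Khazaei substituted access structures into one another and obtained a superpolynomial bound conditional on a conjecture about this operation \cite{Kha18}. We also use substitution, but we assume no conjecture.

Our starting point is the work of Thakor, Chan and Grant on networks with correlated sources \cite{ThaChaGra16}. They observed that the joint entropies of the sources are an incomplete description of their dependence. Their remedy is to generate auxiliary random variables from the sources through chosen conditional distributions, and to enter these in the LP as virtual sources. They proposed approximate common information as one choice, and showed that sufficiently many auxiliary variables determine the distribution.

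The shares of a secret are correlated sources too, which suggests the following question: \emph{can auxiliary random variables take lower bounds for secret sharing beyond the ceiling of the LP?} We show that they can, by a polynomial factor. In contrast to \cite{ThaChaGra16}, the distribution here is unknown, and the auxiliary variables are useful only if they carry little information. We therefore do not try to describe the whole distribution. We capture only the part of the dependence that is used in reconstruction, by means of conditionally independent copies. Such copies go back to Zhang and Yeung \cite{ZhaYeu98}, and arbitrarily many of them were used in \cite{Mat07,Csi14}.

\subsubsection*{Organisation}
Section \ref{sec:bounds} recalls the LP bound and states the main result (Theorem \ref{thm:main}). Section \ref{sec:aux} constructs the auxiliary random variables and shows when they can replace a group of participants (Proposition \ref{prop:digest}). In Section \ref{sec:structure} we define the access structure and prove the theorem. Section \ref{sec:ext} gives some consequences. The longer chain rule calculations are in the appendices.

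\section{Lower Bounds on Share Size}\label{sec:bounds}

All random variables in this paper have finite support. For a family $(X_{v})$ we write $X_{A}=(X_{v}, v\in A)$. For a sequence we write $X_{<u}$ for the terms of index less than $u$, and similarly $X_{\le u}$ and $X_{>u}$. An \emph{access structure} on a finite set $\PP$ of participants is a family $\Gamma$ of subsets of $\PP$ that is closed under taking supersets. Its members are called \emph{authorised}.

\begin{definition}[Scheme]
Let $\epsilon\ge 0$. An \emph{$\epsilon$-scheme} for $\Gamma$ consists of a secret $S$ with $H(S)>0$ and shares $(X_{v}, v\in\PP)$ such that
\begin{align*}
H(S|X_{A}) &\le \epsilon H(S) && \text{for } A\in\Gamma,\\
H(S|X_{A}) &\ge (1-\epsilon) H(S) && \text{for } A\notin\Gamma.
\end{align*}
The scheme is \emph{perfect} if $\epsilon=0$. Its \emph{information ratio} is $\max_{v}H(X_{v})/H(S)$.
\end{definition}

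A lower bound on the entropy of a share is also a lower bound on its length.

\subsection{The Linear Programming Bound}

The LP bound replaces the entropy function of a perfect scheme by an arbitrary polymatroid satisfying the same constraints. For $n=|\PP|$ and $\beta\ge1$, let
\begin{align}\label{eq:ceiling}
h_{\beta}(A) \defined \beta\sum_{j=0}^{|A|-1}(n-j), \qquad
h_{\beta}(A\cup\{S\}) \defined
\begin{cases}
h_{\beta}(A) & \text{if } A\in\Gamma\\
h_{\beta}(A)+1 & \text{otherwise.}
\end{cases}
\end{align}
Csirmaz \cite{Csi97} showed that $h_{1}$ is feasible for every nontrivial access structure. Hence the LP cannot prove that the information ratio exceeds $n$, or that $H(X_{\PP})$ exceeds $n^{2}H(S)$.

\subsection{Exceeding the Bound with Auxiliary Variables}

Throughout the paper, $\delta\defined 2^{-12}$.

\begin{theorem}[Superlinear bound]\label{thm:main}
There is a constant $\kappa>0$ such that, for every sufficiently large $n$, there is an explicit access structure $\Gamma_{n}$ on $n$ participants for which every $\delta$-scheme satisfies
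\begin{align*}
\sum_{v\in\PP}H(X_{v})\ \ge\ H(X_{\PP})\ \ge\ \kappa\, n^{2+1/91}H(S).
\end{align*}
In particular, every perfect scheme for $\Gamma_{n}$ has information ratio at least $\kappa n^{1+1/91}$.
\end{theorem}

Here explicit means that membership in $\Gamma_{n}$ can be decided in time polynomial in $n$. The theorem is proved in Section \ref{sec:structure}. The following example is the source of the contradiction reached there. It is a form of Csirmaz's argument \cite{Csi97}; see \cite{Bei23} for its use with hypergraphs.

\begin{example}\label{ex:outer}
Consider $k$ layers of $t$ participants each, and one further participant $p_{c}$ for each tuple $c\in\{1,\ldots,t\}^{k}$. A coalition is authorised if, for some $c$, it contains $p_{c}$ and participant $c_{i}$ of layer $i$ for every $i$. In a perfect scheme, let $\Xi$ be all the shares in the layers, $\xi_{c}$ the $k$ shares named by $c$, and $P_{c}$ the share of $p_{c}$. For any order on the tuples,
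\begin{align*}
I(\Xi,S;(P_{c})_{c}) \ \ge\ \sum_{c} I(S;P_{c}|\xi_{c},P_{<c}) \ =\ t^{k}H(S).
\end{align*}
Thus the $kt$ shares in $\Xi$ cannot all carry little information about the other shares.
\end{example}

We will replace each participant in the layers by a \emph{block} of participants with an access structure of its own. If the shares are small, then each block can in turn be replaced by one auxiliary random variable that carries little information. Once every layer has been treated, the auxiliary variables violate the inequality in the example.

\section{Auxiliary Random Variables for a Block}\label{sec:aux}

\subsection{Selectors and Blocks}

The chain rule splits the mutual information between two sequences into a grid of terms. With a few additional participants, called \emph{selectors}, each term can be given its own label. A quadratic bound from Shannon inequalities was first obtained in \cite{Wil26}, and we claim no novelty for the order of the bounds in this subsection. We give proofs because we need the following exact forms.

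\begin{lemma}[Selectors]\label{lem:selectors}
Let $M$ and $N$ be powers of two. There are disjoint sets $\QQ',\QQ''$ with $|\QQ'|+|\QQ''|\le 4(M+N)$, and subsets $Q_{uv}\subseteq\QQ'\cup\QQ''$ for $0\le u<M$ and $0\le v<N$, with the following properties.
\begin{enumerate}
\item (Distinctness) If $Q_{uv}\subseteq Q_{u'v'}$ then $(u,v)=(u',v')$.
\item (Chain rule) For any random variables $F_{u}$, $G_{v}$, $E$ and $(X_{q}, q\in\QQ'\cup\QQ'')$,
\begin{align}\label{eq:grid}
\sum_{u,v} I(F_{u};G_{v}|F_{<u},G_{<v},X_{Q_{uv}},E)\le I(F_{<M},X_{\QQ'};G_{<N},X_{\QQ''}|E).
\end{align}
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
See Appendix \ref{app:selectors}.
\end{IEEEproof}

\begin{definition}[Block]
Let $a$ be a power of two, and take the selectors for $M=N=a$. A \emph{block of order $a$} has the left half $\QQ'\cup\{y_{0},\ldots,y_{a-1}\}$ and the right half $\QQ''\cup\{z_{0},\ldots,z_{a-1}\}$. A subset of the block is \emph{qualified} if it contains $Q_{uv}\cup\{y_{u}\}$ or $Q_{uv}\cup\{z_{v}\}$ for some $(u,v)$.
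\end{definition}

Each half has at most $9a$ members. By distinctness, the set
\[
U_{uv}\defined Q_{uv}\cup\{y_{u'}:u'<u\}\cup\{z_{v'}:v'<v\}
\]
is not qualified. It becomes qualified when either $y_{u}$ or $z_{v}$ is added. A \emph{random unqualified set} $U$ is $U_{uv}$ for a uniform pair $(u,v)$. A \emph{random qualified set} $A$ is $U_{uv}\cup\{y_{u}\}$ or $U_{uv}\cup\{z_{v}\}$ with equal probability, again for a uniform pair $(u,v)$.

Let $Z=(L,R)$ be random variables indexed by a block, with $L$ and $R$ corresponding to its halves. For a random subset $U$ we write $Z[U]\defined(U,Z_{U})$. In the rest of this section, $U$ and $A$ are independent of all other variables.

\begin{lemma}\label{lem:block}
For any random variables $T$ and $E$,
\begin{align*}
H(T|Z[U],E)\le 2H(T|Z[A],E)+\frac{I(L;R|E)}{a^{2}}.
\end{align*}
\end{lemma}
\begin{IEEEproof}
Any random variables $F,G,W$ satisfy
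\begin{align*}
H(T|W)=H(T|F,W)+I(T;F|W)\le H(T|F,W)+H(T|G,W)+I(F;G|W).
\end{align*}
Take $F=Z_{y_{u}}$, $G=Z_{z_{v}}$ and $W=(Z_{U_{uv}},E)$. Then average over $(u,v)$ and apply \eqref{eq:grid}.
\end{IEEEproof}

\subsection{Digests}

Let $Z$ be jointly distributed with a secret $S$ and two further variables $B$ and $\Pi$. In the application, $B$ is public information and $\Pi$ is the information from outside the block that is used in reconstruction.

\begin{definition}[Digest]\label{def:digest}
Given $(Z,B)$, draw $(\Pi^{1},S^{1}),\ldots,(\Pi^{N},S^{N})$ independently from the conditional distribution $P_{\Pi S|ZB}$, using fresh randomness. The auxiliary random variable
\[
\xi\defined(\Pi^{l},S^{l},\ l=1,\ldots,N)
\]
is called the \emph{digest of length $N$} of $Z$ for $\Pi$ over $B$.
\end{definition}

A digest is a random function of $(Z,B)$, so it gives no new knowledge to a coalition that holds these variables. The next result gives conditions under which the digest, together with an unqualified part of the block, is nearly as useful as a qualified part.

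\begin{proposition}[Replacing a block]\label{prop:digest}
For a block of order $a$, the digest of length $N\ge1$ satisfies
\begin{align}
I(\xi;Z|B) &\le N\big(I(Z;\Pi|B)+H(S)\big), \label{eq:size}\\
H(S|Z[U],\xi,\Pi,B) &\le 2H(S|Z[A],\Pi,B)+\frac{I(L;R|B)}{Na^{2}}+\frac{I(Z;\Pi|B)}{a^{2}}. \label{eq:replace}
\end{align}
\end{proposition}
\begin{IEEEproof}
Put $(\Pi^{0},S^{0})=(\Pi,S)$. The pairs $(\Pi^{l},S^{l})$, $l=0,\ldots,N$, are independent and identically distributed given $(Z,B)$. Hence $I(\xi;Z|B)\le N I(\Pi,S;Z|B)$, which implies \eqref{eq:size}.

Now apply Lemma \ref{lem:block} with $T=(S^{0},\ldots,S^{N})$ and $E=(\Pi^{0},\ldots,\Pi^{N},B)$. By the chain rule and the symmetry between the pairs,
\begin{align*}
H(T|Z[U],E)\ge\sum_{l=0}^{N}H\big(S^{l}\,\big|\,(S^{l'})_{l'\ne l},Z[U],E\big)=(N+1)H(S|Z[U],\xi,\Pi,B).
\end{align*}
By subadditivity,
\begin{align*}
H(T|Z[A],E)\le (N+1)H(S|Z[A],\Pi,B).
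\end{align*}
Finally, using conditional independence once more,
\begin{align*}
I(L;R|E)\le I(L;R|B)+I(Z;\Pi^{0},\ldots,\Pi^{N}|B)\le I(L;R|B)+(N+1)I(Z;\Pi|B).
\end{align*}
Substituting these three bounds and dividing by $N+1$ gives \eqref{eq:replace}.
\end{IEEEproof}

\begin{remark}
Each secret that remains hidden from the unqualified sets requires $a^{2}$ times its entropy in mutual information between the two halves. If $\Pi$ supplies much less than this, then the initial amount $I(L;R|B)$ is used up after a limited number of copies. From then on, the earlier copies reveal almost all of the next secret.
\end{remark}

\section{An Access Structure with Superlinear Information Ratio}\label{sec:structure}

Proposition \ref{prop:digest} needs upper bounds on several mutual informations, whereas Theorem \ref{thm:main} concerns only the total entropy. To pass from one to the other we include many copies of the blocks, and let selectors decide which copies are active.

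\subsection{Definition of the Access Structure}

Let $\lambda\ge8$ be a power of two. For $i=1,\ldots,7$, set
\begin{align*}
t_{i}\defined\lambda^{3i+1},\qquad a_{i}\defined\lambda^{30-i},\qquad m\defined t_{1}\cdots t_{7}=\lambda^{91}.
\end{align*}
These values are chosen so that
\begin{align}
\lambda a_{j} &\le a_{i} && \text{for } j>i, \label{eq:r1}\\
\lambda t_{j}a_{j} &\le a_{i}^{2} && \text{for all } i,j, \label{eq:r2}\\
\lambda t_{j}a_{j}^{2} &\le t_{i}a_{i}^{2} && \text{for } j<i, \label{eq:r3}\\
\lambda t_{i}^{2}a_{i}^{2} &\le m && \text{for all } i. \label{eq:r4}
\end{align}

The \emph{template} $V$ is a disjoint union of blocks in seven layers. Layer $i$ consists of $t_{i}$ blocks of order $a_{i}$, labelled $(i,\nu)$ for $1\le\nu\le t_{i}$. Let $V_{2i-1}$ be the union of their left halves and $V_{2i}$ the union of their right halves. Thus $V_{1},\ldots,V_{14}$ partition $V$. Let $\CC$ be the set of the $m$ tuples $c=(c_{1},\ldots,c_{7})$ with $1\le c_{i}\le t_{i}$. The \emph{blocks of $c$} are $(1,c_{1}),\ldots,(7,c_{7})$.

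Put $w_{0}\defined1$ and $w_{2i-1}=w_{2i}\defined t_{i}a_{i}$. For $f=0,\ldots,14$, let $M_{f}\defined\delta m/(16w_{f})$, which is a power of two. The set $\PP$ consists of the following participants.
\begin{enumerate}
\item For each $f=1,\ldots,14$, disjoint copies $V_{f}^{l}$ of $V_{f}$, where $0\le l<14M_{f}$.
\item For each $c\in\CC$, a participant $p_{c}$ and a participant $\varphi_{c}$, called its \emph{flag}.
\item For each pair $0\le f<g\le14$, a separate set of selectors for $(M,N)=(M_{f},M_{g})$. Its distinguished subsets are denoted by $Q^{fg}_{uv}$.
\end{enumerate}
The first and third items contribute at most $(14\cdot14\cdot9+105\cdot8)M_{0}<m$ participants. Hence $2m\le|\PP|\le3m$.

An \emph{address} is an array $\bu=(u_{fg})$, indexed by ordered pairs of distinct $f,g\in\{0,\ldots,14\}$, with integer entries $0\le u_{fg}<M_{f}$. It determines
\begin{align*}
Q(\bu)\defined\bigcup_{f<g}Q^{fg}_{u_{fg}u_{gf}},\qquad
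\ell_{f}(\bu)\defined\sum_{g\ne f}u_{fg}<14M_{f}.
\end{align*}
It also \emph{places} the template in $\PP$, by identifying $V_{f}$ with the copy $V_{f}^{\ell_{f}(\bu)}$ for each $f\ge1$.

\begin{definition}[The access structure]\label{def:gamma}
A coalition is authorised if there are an address $\bu$ and a tuple $c\in\CC$ such that the coalition contains
\begin{enumerate}
\item the set $Q(\bu)$,
\item the participant $p_{c}$ and at least $\ell_{0}(\bu)$ flags other than $\varphi_{c}$, and
\item a qualified subset of each of the seven blocks of $c$, as placed by $\bu$.
\end{enumerate}
\end{definition}

This family is closed under taking supersets. There are polynomially many addresses and tuples, so membership can be decided in polynomial time.

From now on we fix a $\delta$-scheme for this access structure and choose the unit of entropy so that $H(S)=1$. Let
\begin{align}\label{eq:gamma}
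\gamma\defined\left(\frac{16}{\delta}\right)^{2}\frac{H(X_{\PP})}{m^{2}},\qquad
\theta\defined\frac{\gamma+1}{\lambda}.
\end{align}
Our aim is to bound $\theta$ below by a positive constant. All constants in the $O(\cdot)$ notation are absolute. In particular, they do not depend on $\lambda$ or on the scheme.

\subsection{Conditioning on a Random Coalition}

Choose a uniform address $\bu$, and then a uniform subset $J\subseteq\CC$ of size $\ell_{0}(\bu)$, independently of the scheme. Note that $|J|\le\delta m$. Define
\begin{align*}
\KK\defined Q(\bu)\ \cup\ \{p_{c},\varphi_{c}:c\in J\}\ \cup\ \bigcup_{f=1}^{14}\ \bigcup_{l<\ell_{f}(\bu)}V_{f}^{l},
\qquad B_{0}\defined(\bu,J,X_{\KK}).
\end{align*}
For $D\subseteq V$, let $Y_{D}$ be the shares of $D$ as placed by $\bu$. Let $P_{c}$ be the share of $p_{c}$.

\begin{proposition}[Properties]\label{prop:conditioning}
The following hold.
\begin{enumerate}
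\item (Access) Fix $\bu$ and $J$, and let $D\subseteq V$ and $\CC'\subseteq\CC\setminus J$. The coalition formed by $\KK$, the placed copy of $D$ and $\{p_{c}:c\in\CC'\}$ is authorised if and only if $D$ is qualified in all the blocks of some $c\in\CC'$.
\item (Dependence within the template) For distinct $f,g\ge1$ and every $D\subseteq V$,
\begin{align}\label{eq:pair}
I(Y_{V_{f}};Y_{V_{g}}|Y_{D},B_{0})\le\gamma w_{f}w_{g}.
\end{align}
\item (Dependence on one share)
\begin{align}\label{eq:single}
\frac1m\sum_{c\in\CC}I(P_{c};Y_{V}|B_{0})\le\gamma\sum_{f=1}^{14}w_{f}.
\end{align}
\end{enumerate}
\end{proposition}
\begin{IEEEproof}
See Appendix \ref{app:conditioning}.
\end{IEEEproof}

\subsection{Replacing the Layers by Digests}

Let $Z^{i,\nu}$ be the shares of the placed block $(i,\nu)$. Choose a uniform tuple $\bc\in\CC$ and, for each $j$, a random qualified set $A_{j}$ for blocks of order $a_{j}$. These choices, and the random choices made in steps 1) and 3) below, are independent of one another, of $(\bu,J)$ and of the scheme.

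We construct a digest $\xi^{i,\nu}$ for every block, one layer at a time. We abbreviate
\[
Z_{i}\defined Z^{i,\bc_{i}},\qquad \xi_{i}\defined\xi^{i,\bc_{i}}.
\]
Round $i$, for $i=1,\ldots,7$, has three steps.

\begin{enumerate}
\item (Sampling) For each layer $j\ge i$, choose a length uniformly from $\{0,\ldots,\delta t_{j}-1\}$. Sample that many blocks of layer $j$, uniformly and with replacement. Let $B_{i}'$ consist of $B_{i-1}$, the lists of sampled blocks, and all the shares in these blocks.

\item (Digests) Let
\[
\Pi_{i}\defined\big(\bc,\ P_{\bc},\ \xi_{<i},\ (Z_{j}[A_{j}])_{j>i}\big).
\]
For each $\nu$, consider the joint distribution of $(Z^{i,\nu},B_{i}',\Pi_{i},S)$ given $\bc_{i}=\nu$. For this distribution, Definition \ref{def:digest} with $N=\lambda t_{i}$ specifies a channel with input $(Z^{i,\nu},B_{i}')$. This input is independent of $\bc$, so the channel can be applied whatever the value of $\bc$. Let $\xi^{i,\nu}$ be its output, generated with fresh randomness.

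\item (Publishing) Choose a random unqualified set $U_{i}$ for blocks of order $a_{i}$. Let $B_{i}$ consist of $B_{i}'$ and $Z^{i,\nu}[U_{i}]$ for all $\nu$.
\end{enumerate}

Conditioning on a sample of random length, as in step 1), is a standard way to reduce dependence (see, for example, \cite{RagTan12}). Here it also makes a typical block of layer $i$ only weakly dependent on the digests $\xi_{<i}$. This is what allows the procedure to be repeated.

Let $\Omega$ consist of the secret, all the shares, $(\bu,J)$, and all the choices in steps 1) and 3). The pair formed by $\Omega$ and the family of all digests is independent of $(\bc,A_{1},\ldots,A_{7})$. Given $\Omega$, the digests are independent, and the distribution of $\xi^{j,\nu}$ depends only on $(Z^{j,\nu},B_{j}')$. Consequently, let $\TT$ be a set of blocks and let $F$ be a function of $\Omega$ that determines $B_{j}'$ whenever $(j,\nu)\in\TT$. The digests $\xi^{\TT}$ of these blocks satisfy
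\begin{align}\label{eq:leak}
I(\xi^{\TT};\Omega|F)=H(\xi^{\TT}|F)-H(\xi^{\TT}|\Omega)\le\sum_{(j,\nu)\in\TT}I(\xi^{j,\nu};Z^{j,\nu}|B_{j}').
\end{align}

We measure the information in a digest of layer $i$, and the reconstruction error after round $i$, by
\begin{align*}
s_{i} &\defined\frac{1}{t_{i}}\sum_{\nu=1}^{t_{i}}I(\xi^{i,\nu};Z^{i,\nu}|B_{i}'), && 1\le i\le 7,\\
e_{i} &\defined H\big(S\,\big|\,B_{i},\bc,P_{\bc},\xi_{\le i},(Z_{j}[A_{j}])_{j>i}\big), && 0\le i\le 7.
\end{align*}

\begin{proposition}[Information and error]\label{prop:rounds}
For every $i$ we have $s_{i}=O(\theta\lambda t_{i}a_{i}^{2})$. Moreover, $e_{7}\le2^{8}\delta+O(\theta)$.
\end{proposition}
\begin{IEEEproof}
See Appendix \ref{app:rounds}.
\end{IEEEproof}

\subsection{The Lower Bound}

It remains to apply the argument of Example \ref{ex:outer} to the digests.

\begin{IEEEproof}[Proof of Theorem \ref{thm:main}]
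Call a tuple \emph{good} if it is not in $J$ and none of its blocks was sampled in any round. The set $\GG$ of good tuples is determined by the choices recorded in $B_{7}$. There are $28$ samples, and each covers at most a fraction $\delta$ of its layer. Hence $|\GG|\ge(1-29\delta)m$.

Let $\Xi$ be the family of all digests, and let $\xi^{c}$ be the seven digests of the blocks of $c$. By \eqref{eq:leak}, Proposition \ref{prop:rounds} and \eqref{eq:r4},
\begin{align}\label{eq:upper}
I(\Xi,S;P_{\GG}|B_{7})\le 1+I(\Xi;\Omega|B_{7})\le1+\sum_{i=1}^{7}t_{i}s_{i}=1+O(\theta m).
\end{align}

For a bound in the other direction, fix $(\bu,J)$ and the choices in steps 1) and 3). Order $\GG$ lexicographically, and let $P_{<c}$ be the shares $P_{c'}$ of the good tuples $c'$ before $c$. For $c\in\GG$, consider the coalition formed by
\begin{itemize}
\item the participants whose shares are recorded in $B_{7}$,
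\item the seven placed blocks of $c$, and
\item the participants $p_{c'}$ with $c'\in\GG\setminus\{c\}$.
\end{itemize}
Each such $c'$ has a block that is not a block of $c$. This block was never sampled, so if it lies in layer $i$, the coalition holds exactly the unqualified set $U_{i}$ in it. By Proposition \ref{prop:conditioning}, the coalition is not authorised.

The triple $(\xi^{c},P_{<c},B_{7})$ is obtained from the shares of this coalition using independent randomness. By data processing, $H(S|\xi^{c},P_{<c},B_{7})\ge1-\delta$. Therefore
\begin{align*}
I(\Xi,S;P_{\GG}|B_{7})
&=\sum_{c\in\GG}I(\Xi,S;P_{c}|P_{<c},B_{7})\\
&\ge\sum_{c\in\GG}I(S;P_{c}|\xi^{c},P_{<c},B_{7})\\
&\ge(1-\delta)|\GG|-\sum_{c\in\CC}H(S|\xi^{c},P_{c},B_{7}).
\end{align*}
Averaged over the choices that were fixed, the last sum equals $me_{7}$. Comparing with \eqref{eq:upper} and using Proposition \ref{prop:rounds}, we obtain
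\begin{align*}
1-30\delta-2^{8}\delta\le\frac1m+O(\theta).
\end{align*}
The left side exceeds $0.9$, and $1/m\le1/\lambda\le\theta$. Thus $\theta$ is at least a positive absolute constant. For large $\lambda$, \eqref{eq:gamma} now gives
\[
H(X_{\PP})\ge\kappa'\lambda m^{2}=\kappa' m^{2+1/91}
\]
for an absolute constant $\kappa'>0$.

Given a large $n$, take the largest power of two $\lambda$ with $3\lambda^{91}\le n$. Let $\Gamma_{n}$ be the access structure of Definition \ref{def:gamma}, padded to $n$ participants with participants that do not affect authorisation. Since $m>n/(3\cdot2^{91})$, the theorem follows.
\end{IEEEproof}

\section{Extensions}\label{sec:ext}

We note three consequences of the form in which Theorem \ref{thm:main} is stated.

First, the theorem bounds the joint entropy of the shares, and not only the sum of their entropies. Since $H(X_{\PP}|S)\ge H(X_{\PP})-H(S)$, the dealer of any scheme for $\Gamma_{n}$ needs at least a constant times $n^{2+1/91}$ random bits for each bit of entropy in the secret.

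Second, the theorem covers statistical security with constant error. Suppose that $S$ is a uniform bit and that every authorised coalition recovers it with error probability at most $\eta\le1/2$. Suppose also that, for every other coalition, the two conditional distributions of its shares are within total variation distance $\eta$. Then the scheme is an $\epsilon$-scheme, where $\epsilon$ is the binary entropy of $\eta$. Hence, for a small enough constant $\eta$, the average share has at least $\kappa n^{1+1/91}$ bits.

Third, the theorem shows that Csirmaz's polymatroid is far from being an entropy function. If the function $h_{\beta}$ in \eqref{eq:ceiling} is a limit of entropy functions, then the approximating distributions are eventually $\delta$-schemes. For $\Gamma=\Gamma_{n}$, this is impossible when $\beta<\kappa n^{1/91}$.

Our proof uses a number of copies that grows polynomially with $n$. It therefore does not conflict with the known limitations of inequalities in few variables \cite{BeiOrl09,MarPadYan16}.

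\section{Conclusion}

We have shown that the information ratio of an access structure can exceed the number of participants by a polynomial factor, with no assumption on the scheme. Shannon inequalities on the shares alone cannot prove this. They suffice once suitable auxiliary random variables have been added.

The exponent $1/91$ is unlikely to be the best that the method can give. A superpolynomial lower bound remains open, and it would need different access structures. Indeed, $\Gamma_{n}$ is described by a formula of polynomial size with threshold gates, and so it has a scheme with shares of polynomial size. One obstacle to going further is that each copy in a digest is charged for all its information about the block, and not only for the part needed to recover the secret.

\appendices

\section{Proof of Lemma \ref{lem:selectors}}\label{app:selectors}

For $M=N=1$, take all the sets to be empty.

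Suppose that selectors for $(M,N)$ are given. We construct selectors for $(M,2N)$. Take two disjoint copies $\QQ''_{0},\QQ''_{1}$ of $\QQ''$ and two new elements $q_{0},q_{1}$. Let $Q_{uv}^{b}$ be the image of $Q_{uv}$ when $\QQ''$ is replaced by $\QQ''_{b}$. The new selector sets are $\QQ'\cup\{q_{0},q_{1}\}$ and $\QQ''_{0}\cup\QQ''_{1}$. For $v<N$, the new distinguished subsets at $(u,v)$ and $(u,N+v)$ are respectively
\begin{align*}
\{q_{0}\}\cup Q^{0}_{uv}\qquad\text{and}\qquad\{q_{1}\}\cup\QQ''_{0}\cup Q^{1}_{uv}.
\end{align*}
Two subsets of the same form are incomparable by the induction hypothesis. Two subsets of different forms are incomparable because of $q_{0}$ and $q_{1}$.

For the chain rule property, let
\[
F=(F_{<M},X_{\QQ'}),\qquad G^{b}=(G_{bN},\ldots,G_{bN+N-1},X_{\QQ''_{b}}).
\]
Then
\begin{align*}
I(F,X_{q_{0}},X_{q_{1}};G^{0},G^{1}|E)
&=I(F,X_{q_{0}},X_{q_{1}};G^{0}|E)+I(F,X_{q_{0}},X_{q_{1}};G^{1}|G^{0},E)\\
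&\ge I(F;G^{0}|X_{q_{0}},E)+I(F;G^{1}|X_{q_{1}},G^{0},E).
\end{align*}
Applying \eqref{eq:grid} for $(M,N)$ to each of the last two terms gives \eqref{eq:grid} for $(M,2N)$. Selectors for $(2M,N)$ are constructed symmetrically.

It remains to count. Doubling $N$ changes the sizes of $(\QQ',\QQ'')$ from $(x,y)$ to $(x+2,2y)$. Doubling $M$ changes them to $(2x,y+2)$. By symmetry, assume $M\le N$. Doubling the second and first parameters alternately leads from $(1,1)$ to $(M,M)$, with sizes $(4M-4,2M-2)$. Doubling only the second parameter from there, we reach $(M,N)$ with at most
\[
4M+2\log_{2}(N/M)+2N\le4(M+N)
\]
selectors.

\section{Proof of Proposition \ref{prop:conditioning}}\label{app:conditioning}

We begin with the access property. The selectors in the coalition are exactly $Q(\bu)$. By distinctness, $\bu$ is the only address that can be used in Definition \ref{def:gamma}. The flags in the coalition are exactly those of the $\ell_{0}(\bu)$ tuples in $J$. Hence the condition on flags holds for $c$ if and only if $c\notin J$. For such a tuple, $p_{c}$ is present if and only if $c\in\CC'$. Finally, $\KK$ is disjoint from the placed template. This proves 1).

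For the other two properties, generate $J$ as the first $\ell_{0}(\bu)$ terms of a uniformly random ordering $\pi_{0},\pi_{1},\ldots$ of $\CC$, chosen independently of $\bu$. Put $V_{0}^{l}\defined\{p_{\pi_{l}},\varphi_{\pi_{l}}\}$. Then
\[
\KK=Q(\bu)\cup\bigcup_{f=0}^{14}\ \bigcup_{l<\ell_{f}(\bu)}V_{f}^{l}.
\]
Let $W_{f}$ be the shares of $V_{f}^{\ell_{f}(\bu)}$, so that $W_{f}=Y_{V_{f}}$ for $f\ge1$.

Fix $0\le f<g\le14$, and let $D$ be a subset of the union of the sets $V_{f'}$ with $f'\ge1$ and $f'\notin\{f,g\}$. We claim that
\begin{align}\label{eq:claim}
I(W_{f};W_{g}|Y_{D},X_{\KK},\bu,\pi)\le\frac{H(X_{\PP})}{M_{f}M_{g}}=\gamma w_{f}w_{g}.
\end{align}
To see this, fix $\pi$ and all the entries of $\bu$ except $u=u_{fg}$ and $v=u_{gf}$. Then $\ell_{f}(\bu)=o_{f}+u$ and $\ell_{g}(\bu)=o_{g}+v$ for fixed integers $o_{f},o_{g}$, and the other values $\ell_{f'}(\bu)$ are fixed. In particular, the placement of $D$ is fixed.

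Let $F_{u}$ be the shares of $V_{f}^{o_{f}+u}$ and $G_{v}$ the shares of $V_{g}^{o_{g}+v}$. The variable $(Y_{D},X_{\KK})$ consists of $F_{<u}$, $G_{<v}$, the shares of $Q^{fg}_{uv}$, and a collection $E$ of shares that does not depend on $(u,v)$. By \eqref{eq:grid}, the sum of the conditional mutual informations over $(u,v)$ is at most $H(X_{\PP})$. Averaging proves \eqref{eq:claim}.

Suppose that $f,g\ge1$. The left side of \eqref{eq:claim} depends on $\pi$ only through $J$, so we obtain \eqref{eq:pair} when $D$ is disjoint from $V_{f}\cup V_{g}$. By the chain rule, conditioning further on parts of $Y_{V_{f}}$ and $Y_{V_{g}}$ cannot increase their mutual information. This proves 2).

Now take $f=0$ and $D=V_{1}\cup\cdots\cup V_{g-1}$ in \eqref{eq:claim}, and sum over $g=1,\ldots,14$. This gives
\begin{align*}
I(W_{0};Y_{V}|X_{\KK},\bu,\pi)\le\gamma\sum_{g=1}^{14}w_{g}.
\end{align*}
The variable $W_{0}$ includes $P_{c}$ for $c=\pi_{\ell_{0}(\bu)}$, and given $(\bu,J)$ this tuple is uniform on $\CC\setminus J$. For $c\in J$, the share $P_{c}$ is part of $X_{\KK}$, so its conditional mutual information with $Y_{V}$ is zero. The average over $\CC$ is therefore at most the average over $\CC\setminus J$. This proves 3).

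\section{Proof of Proposition \ref{prop:rounds}}\label{app:rounds}

Write $Z_{i}=(L_{i},R_{i})$ for the two halves, and define
\begin{align*}
\tau_{i}\defined I(L_{i};R_{i}|B_{i}',\bc_{i}),\qquad \mu_{i}\defined I(Z_{i};\Pi_{i}|B_{i}',\bc_{i}).
\end{align*}
Apply Proposition \ref{prop:digest} given $\bc_{i}=\nu$, with $U=U_{i}$ and $A=A_{i}$, and average over $\nu$. This is permitted because $U_{i}$ and $A_{i}$ are independent of $(Z_{i},B_{i}',\Pi_{i},S,\xi_{i})$. Since $(B_{i},\bc)$ determines $(B_{i}',Z_{i}[U_{i}])$, and $B_{i}'$ determines $B_{i-1}$, we obtain
\begin{align}
s_{i} &\le\lambda t_{i}(\mu_{i}+1), \label{eq:srec}\\
e_{i} &\le 2e_{i-1}+\frac{\tau_{i}}{\lambda t_{i}a_{i}^{2}}+\frac{\mu_{i}}{a_{i}^{2}}. \label{eq:erec}
\end{align}

\subsection{The Effect of Sampling}

Put $r_{j}\defined\delta t_{j}$. In round $i$, the sample from layer $j$ and the coordinate $\bc_{j}$ are jointly distributed as $(\nu_{0},\ldots,\nu_{\ell-1})$ and $\nu_{\ell}$. Here $\nu_{0},\ldots,\nu_{r_{j}-1}$ are independent uniform labels and $\ell$ is uniform on $\{0,\ldots,r_{j}-1\}$. In each of the three estimates below, we fix these labels for the layers concerned. We also fix the other coordinates of $\bc$ and all other choices in steps 1) and 3), and then average over the lengths. The fixed choices are independent of $(\bu,J)$ and of the scheme, so \eqref{eq:pair} applies to any set $D$ that they determine.

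First consider $\tau_{i}$. Let $F_{\ell}$ and $G_{\ell}$ be the halves of $Z^{i,\nu_{\ell}}$. The terms $I(F_{\ell};G_{\ell}|F_{<\ell},G_{<\ell},B_{i-1})$ are the diagonal terms in the double chain rule expansion of $I(F_{<r_{i}};G_{<r_{i}}|B_{i-1})$. This quantity is at most $I(Y_{V_{2i-1}};Y_{V_{2i}}|B_{i-1})$. Hence \eqref{eq:pair} gives
\begin{align}\label{eq:tau}
\tau_{i}\le\frac{\gamma(t_{i}a_{i})^{2}}{r_{i}}=O(\theta\lambda t_{i}a_{i}^{2}).
\end{align}

Next, let $j>i$, and sum $I(Z_{i};Z_{j}|Z_{>j},B_{i}',\bc)$ over the lengths of the samples from layers $i$ and $j$. By the double chain rule, the sum is at most
\[
I(Y_{V_{2i-1}},Y_{V_{2i}};Y_{V_{2j-1}},Y_{V_{2j}}|Y_{D},B_{0}).
\]
Here $D$ consists of the part of the template recorded in $B_{i-1}$, the blocks sampled from the other layers in round $i$, and the blocks of $\bc$ in the layers after $j$. This mutual information splits into four terms of the form \eqref{eq:pair}. Using \eqref{eq:r1},
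\begin{align}\label{eq:cross}
I(Z_{i};Z_{j}|Z_{>j},B_{i}',\bc)\le\frac{4\gamma\, t_{i}a_{i}\,t_{j}a_{j}}{r_{i}r_{j}}=O(\theta a_{i}^{2}).
\end{align}

Finally, sum $I(Z_{i};\xi_{<i}|Z_{>i},B_{i}',\bc)$ over the length of the sample from layer $i$. The digests $\xi_{<i}$ were generated before this sample was drawn, and depend neither on it nor on $\bc_{i}$. By the chain rule, the sum is at most $I(\xi_{<i};\Omega|F)$. Here $F$ consists of $B_{i-1}$, $Z_{>i}$ and the shares sampled from the other layers in round $i$. Since $F$ determines $B_{j}'$ for $j<i$, we can apply \eqref{eq:leak}. Averaging over the fixed choices gives
\begin{align}\label{eq:old}
I(Z_{i};\xi_{<i}|Z_{>i},B_{i}',\bc)\le\frac{1}{\delta t_{i}}\sum_{j<i}s_{j}.
\end{align}

\subsection{The Induction}

The variables $B_{i}'$, $Z_{i}$, $Z_{>i}$ and $\xi_{<i}$ are all generated from $(Y_{V},B_{0},\bc)$ using independent randomness. By data processing, \eqref{eq:single} and \eqref{eq:r2},
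\begin{align}\label{eq:pterm}
I(Z_{i};P_{\bc}|\xi_{<i},Z_{>i},B_{i}',\bc)\le I(Y_{V};P_{\bc}|B_{0},\bc)=O(\theta a_{i}^{2}).
\end{align}

The sets $A_{j}$ and the coordinates of $\bc$ are independent of one another, of $\Omega$ and of the digests. Therefore
\begin{align*}
\mu_{i}&\le I(Z_{i};Z_{>i},\xi_{<i},P_{\bc}|B_{i}',\bc)\\
&=\sum_{j>i}I(Z_{i};Z_{j}|Z_{>j},B_{i}',\bc)+I(Z_{i};\xi_{<i}|Z_{>i},B_{i}',\bc)+I(Z_{i};P_{\bc}|\xi_{<i},Z_{>i},B_{i}',\bc).
\end{align*}
We also have $\theta a_{i}^{2}\ge1$. Thus \eqref{eq:cross}--\eqref{eq:pterm} imply
\begin{align}\label{eq:mu}
\mu_{i}+1\le O(\theta a_{i}^{2})+\frac{1}{\delta t_{i}}\sum_{j<i}s_{j}.
\end{align}

Suppose that $s_{j}=O(\theta\lambda t_{j}a_{j}^{2})$ for all $j<i$, which is vacuous for $i=1$. By \eqref{eq:r3}, the last term in \eqref{eq:mu} is $O(\theta a_{i}^{2})$. Hence $\mu_{i}+1=O(\theta a_{i}^{2})$, and \eqref{eq:srec} gives $s_{i}=O(\theta\lambda t_{i}a_{i}^{2})$. There are only seven rounds, so the constants remain absolute. This proves the first assertion.

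Substituting the bound on $\mu_{i}$ and \eqref{eq:tau} into \eqref{eq:erec} gives
\[
e_{i}\le2e_{i-1}+O(\theta).
\]
It remains to bound $e_{0}$. The event $\bc\in J$ has probability at most $\delta$. Outside this event, the shares conditioned on in $e_{0}$ are those of an authorised coalition, by Proposition \ref{prop:conditioning}. Hence $e_{0}\le2\delta$, and so $e_{7}\le2^{8}\delta+O(\theta)$.

\end{document}
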